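\documentclass{amsart}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\newcommand{\dd}{\partial}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\UU}{\mathbb U}
\newcommand{\XX}{\mathcal X}
\newcommand{\TT}{\mathcal T}
\newcommand{\alg}{\mathrm{alg}}
\newcommand{\gen}[1]{\langle #1\rangle}
\DeclareMathOperator{\ord}{ord}

\title{Unirational differential fields need not be flat}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The general solution of $x'z'''-x''y'''+x'''y''=(y'')^2$ is shown to be a rational expression in two arbitrary functions and their derivatives, although it has no invertible parametrization, algebraic or smooth. Hence the differential L\"uroth theorem fails in two variables even up to algebraic extensions, and a control system that is linearizable by dynamic feedback need not be flat.
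\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be a field of characteristic zero with commuting derivations $\Delta=\{\delta_1,\dots,\delta_m\}$, $m\geq 1$. A finitely generated $\Delta$-field extension $L$ of $K$ is \emph{unirational} if it embeds over $K$ in the field $K\gen{u_1,\dots,u_n}$ generated by finitely many $\Delta$-indeterminates. It is \emph{flat} if $L^{\alg}=K\gen{v_1,\dots,v_d}^{\alg}$ for some $v_1,\dots,v_d$ that are $\Delta$-algebraically independent over $K$. Both notions concern the general solution of an underdetermined system. The geometric characterizations of differentially closed fields, due to Pierce and Pillay \cite{PiPi} and, for several derivations, to Le\'on S\'anchez \cite{LS}, provide solutions to the system given by an irreducible subvariety of a prolongation that dominates its base. Unirationality means that the general solution can be written down, without integration, in terms of arbitrary functions. Flatness means that this can be done by algebraic formulas in such a way that the arbitrary functions can be recovered from the solution, again without integration.

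In the absence of derivations every finitely generated extension is flat. With one derivation this is no longer so: Hilbert \cite{Hi} showed that $z'=(y'')^2$ has no parametrization at all. Cartan \cite{Ca} characterized the parametrizable systems whose solutions depend on one arbitrary function, and for these the parametrization can be taken invertible. The algebraic counterpart is Ritt's analogue of L\"uroth's theorem (\cite{Ri}, Chap.~II): for $m=1$, a differential field $L$ with $K\neq L$ and $K\subseteq L\subseteq K\gen{u}$ has the form $K\gen{v}$. In the appendix of \cite{Ri}, Ritt asks for an extension to two indeterminates. Ollivier \cite{Ol} showed that the literal extension is false. What remained is the problem up to algebraic extensions: is every unirational ordinary differential field flat?\footnote{For $m\geq 2$ there are linear counterexamples, such as $K\gen{\delta_1u,\delta_2u}$, which come from torsion-free modules that are not free. Finitely generated modules of this kind do not exist for $m=1$.}

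In control theory, where the term flat was introduced by Fliess, L\'evine, Martin and Rouchon \cite{FLMR1}, this becomes the question whether every system that is linearizable by dynamic feedback is flat (see \cite{FLMR2}, \cite{FLMR3}, and the discussion of Monge parametrizations in \cite{AP}). The answer is positive for systems with one input \cite{CLM} and for driftless systems with two inputs \cite{MR}. The main general obstruction to flatness, the ruled manifold criterion of Rouchon \cite{Ro} and Sluis \cite{Sl}, is satisfied by every parametrizable system, so it cannot separate the two notions.\footnote{Positive answers in general have been announced in \cite{Ch} and \cite{Le}. Theorem \ref{smooth} excludes a positive answer under the definitions recalled in Section 4. We have not tried to locate the discrepancy.}

We answer both questions in the negative. For $k\geq 3$ consider the equation
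\begin{equation}\label{E}
x'z^{(k)}-x''y'''+x'''y''=(y'')^2.
\end{equation}
We will prove that {\it the general solution of \eqref{E} has a rational parametrization by two arbitrary functions, but \eqref{E} is not flat, and does not become flat if one extends the base field, adjoins free unknowns, or allows smooth local formulas in place of algebraic ones} (Theorems \ref{main} and \ref{smooth}). For $k\geq 5$ it does not become flat even if the independent variable may be changed, as it may in the work of Hilbert and Cartan.

Equation \eqref{E} is the Pl\"ucker relation among the Wronskian minors of two functions, and this gives the parametrization. The two functions are recovered from $x,y,z$ only by solving a linear equation of order two, whose Riccati equation is
\begin{equation}\label{R}
x'(\rho'+\rho^2)-x''\rho+y''=0.
\end{equation}
The main point is that this integration cannot be avoided: the leading coefficients of \emph{any} parametrization of \eqref{E} yield a solution of \eqref{R}. If the parametrization were invertible, that solution would be a function of $x,y,z$ and their derivatives, and no such function exists. Differentiating with respect to the highest derivative of a parameter is Hilbert's method, and it also underlies \cite{Ro} and \cite{Sl}. Here we use the three highest derivatives together, and obtain a differential equation where those arguments give an algebraic one.

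Section 2 contains the computation that produces the Riccati equation. In Section 3 we construct the parametrization and prove the algebraic theorem, for any number of commuting derivations. Section 4 treats smooth formulas and changes of the independent variable.

\section{Differentiating with respect to the highest derivatives}

All fields have characteristic zero. Recall that a derivation extends uniquely to an algebraic extension, so that commutation relations among derivations persist there. The following notion isolates what we need about functions of a parameter and its derivatives.

\begin{definition}
A \emph{jet field} is a field $A$ with derivations $D,\dd_0,\dd_1,\dots$ such that the $\dd_j$ commute with each other, each element of $A$ is killed by all but finitely many $\dd_j$, and
\begin{displaymath}
[\dd_0,D]=0,\qquad [\dd_j,D]=\dd_{j-1}\quad (j\geq 1).
\end{displaymath}
The \emph{order} of $f\in A$, written $\ord f$, is the largest $j$ with $\dd_jf\neq 0$, or $-\infty$ if there is none.
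\end{definition}

\begin{remark}\label{basic} \
\begin{enumerate}
\item Let $r\geq 0$. The elements of order at most $r$ form a subfield, which is stable under all the $\dd_j$. If $\ord f\leq r$, then $\ord Df\leq r+1$ and $\dd_{r+1}Df=\dd_rf$. If $\ord f=-\infty$, then $\ord Df=-\infty$.
\item Let $(F,D)$ be an ordinary differential field and $v$ a differential indeterminate over $F$. Then $F\gen{v}^{\alg}$ is a jet field, with $\dd_j=\dd/\dd v^{(j)}$.
\end{enumerate}
\end{remark}

In the next proposition the factor $J$ accounts for a change of the independent variable. Only the case $J=1$ is needed in Section 3.

\begin{proposition}\label{key}
Let $A$ be a jet field and $0\neq J\in A$, and write $f'=Df/J$. Suppose that $x,y,z\in A$ satisfy $x'\neq 0$ and
\begin{equation}\label{E3}
x'z'''-x''y'''+x'''y''-(y'')^2=0.
\end{equation}
Let $r$ be the maximum of the orders of $x,y,z$, and assume $r\geq 0$ and $r\geq\ord J$. Then $\dd_rx\neq 0$, and $\rho=\dd_ry/\dd_rx$ is a solution of \eqref{R}.
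\end{proposition}

\begin{proof}
Put $e_j=J^j\dd_{r+j}$ for $j\geq 0$, and $\kappa=J'/J$. For $j\geq 1$ we have $\dd_{r+j}J=0$. Hence the derivations $e_1,e_2,e_3$ commute, and
\begin{equation}\label{comm}
e_j(f')=(e_jf)'-j\kappa\, e_jf+e_{j-1}f\qquad (j\geq 1,\ f\in A).
\end{equation}
Let $g$ be one of $x,y,z$, and set $g_0=\dd_rg$ and $g_*=e_1(g'')$. Then $\ord g_0\leq r$ and $\ord g^{(i)}\leq r+i$. So \eqref{comm} gives
\begin{displaymath}
e_1(g')=e_2(g'')=e_3(g''')=g_0,\qquad e_2(g''')=g_0'-2\kappa g_0+g_*.
\end{displaymath}
Now $e_2g_*=e_1e_2(g'')=e_1g_0=0$, while $g_0'$ and $\kappa$ have order at most $r+1$. Therefore $e_2^2(g''')=0$. Also $e_2^2(g'')=0$ and $e_2(g')=0$.

Write $(\alpha,\beta,\gamma)=(x_0,y_0,z_0)$. This triple is nonzero by the choice of $r$. Applying $e_3$ to \eqref{E3} gives
\begin{equation}\label{one}
x'\gamma-x''\beta+y''\alpha=0,
\end{equation}
and applying $e_1$ to \eqref{one} gives
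\begin{equation}\label{two}
\alpha\gamma-x_*\beta+y_*\alpha=0.
\end{equation}
Next apply $\frac12e_2^2$ to \eqref{E3}. Each term of \eqref{E3} is a product $fh$ with $e_2^2f=e_2^2h=0$, so it contributes $(e_2f)(e_2h)$. Thus
\begin{equation}\label{three}
-\alpha(\beta'-2\kappa\beta+y_*)+(\alpha'-2\kappa\alpha+x_*)\beta-\beta^2=0.
\end{equation}
The sum of \eqref{two} and \eqref{three} is
\begin{equation}\label{four}
\alpha\gamma=\alpha\beta'-\alpha'\beta+\beta^2.
\end{equation}
If $\alpha=0$, then $\beta=0$ by \eqref{four}, and then $\gamma=0$ by \eqref{one}, which is impossible. So $\alpha\neq 0$. With $\rho=\beta/\alpha$, equation \eqref{four} reads $\gamma/\alpha=\rho'+\rho^2$. Dividing \eqref{one} by $\alpha$ we obtain \eqref{R}.
\end{proof}

To check the hypothesis on $J$ in Section 4 we will use the following lemma.

\begin{lemma}\label{time}
Let $A$ be a jet field, let $t\in A$ be such that $J=Dt\neq 0$, and write $f'=Df/J$. Put $\nabla_jf=\dd_jf-f'\,\dd_jt$. If $f\in A$ and $\nabla_jf\neq 0$ for some $j$, then $\ord f''\geq 0$ and $\ord f''\geq\ord J$.
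\end{lemma}

\begin{proof}
For $g\in A$ and $j\geq 1$ we have
\begin{displaymath}
\dd_j(g')=\frac{D\dd_jg+\dd_{j-1}g}{J}-g'\,\frac{D\dd_jt+\dd_{j-1}t}{J}.
\end{displaymath}
Subtracting $g''\dd_jt$ from both sides gives
\begin{equation}\label{nabla}
\nabla_j(g')=(\nabla_jg)'+J^{-1}\nabla_{j-1}g.
\end{equation}
Let $r$ be the largest index with $\nabla_rf\neq 0$. By \eqref{nabla},
\begin{displaymath}
\nabla_{r+1}(f')=J^{-1}\nabla_rf,\qquad \nabla_j(f')=0\ \ (j\geq r+2),\qquad \nabla_{r+2}(f'')=J^{-2}\nabla_rf.
\end{displaymath}

We claim that $n=\ord t$ is at most $r+1$. Suppose $n\geq r+2$. We have $\dd_{r+1}f=f'\dd_{r+1}t$ and $\dd_nf=f'\dd_nt$. Apply $\dd_n$ to the first equality and $\dd_{r+1}$ to the second. Comparing the results, $\dd_n(f')\,\dd_{r+1}t=\dd_{r+1}(f')\,\dd_nt$, and hence
\begin{displaymath}
\nabla_n(f')\,\dd_{r+1}t=\nabla_{r+1}(f')\,\dd_nt.
\end{displaymath}
The left side is zero and the right side is not. This proves the claim.

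It follows that $\ord J\leq r+2$ and that $\dd_{r+2}(f'')=\nabla_{r+2}(f'')\neq 0$.
\end{proof}

\section{Wronskians and a unirational field that is not flat}

Fix $k\geq 3$. We begin with a single derivation $\delta$, also denoted by a prime. The parametrization of \eqref{E} comes from the structure theorem for modules over a ring of ordinary differential operators. Its use to parametrize linear systems is standard; see Fliess \cite{Fl}.

\begin{fact}[\cite{Ja}, Chap.~3]\label{pid}
Let $(F,\delta)$ be a differential field and $F[\delta]$ its ring of linear differential operators. Every finitely generated left $F[\delta]$-module is the direct sum of a free module and a module of finite dimension over $F$.
\end{fact}

\begin{proposition}\label{param}
Let $\xi,u$ be differential indeterminates over $\QQ$. There are $x,y,z,\eta\in\QQ\gen{\xi,u}$ with the following properties.
\begin{enumerate}
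\item The triple $(x,y,z)$ satisfies \eqref{E}. Moreover $x'=\xi\eta'-\xi'\eta$, and both $\xi$ and $\eta$ are solutions of
\begin{equation}\label{lin}
x'f''-x''f'+y''f=0.
\end{equation}
\item The elements
\begin{displaymath}
x^{(j)},\ y^{(j)}\ \ (j\geq 0),\qquad z,z',\dots,z^{(k-1)},\qquad \xi,\ \xi',\ \eta
\end{displaymath}
are algebraically independent over $\QQ$ and generate the field $\QQ\gen{\xi,u}$.
\end{enumerate}
\end{proposition}

In particular, $(x,y,z)$ is a generic point of the general solution of \eqref{E}.

\begin{proof}
We start with $\xi$ and $\eta$, and find $u$ afterwards. Let $F=\QQ\gen{\xi}$, and for $i=0,1,2$ let
\begin{displaymath}
P_i=\xi^{(i)}\delta^{i+1}-\xi^{(i+1)}\delta^{i}\in F[\delta].
\end{displaymath}
Let $M$ be the $F$-vector space with basis the symbols
\begin{equation}\label{basis}
\eta^{(j)}\ \ (j\geq 0),\qquad x,\qquad y',\ y,\qquad z^{(k-1)},\dots,z',\ z.
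\end{equation}
Make $M$ an $F[\delta]$-module by letting $\delta$ act on these symbols as the notation suggests, together with
\begin{equation}\label{wron}
\delta x=P_0\eta,\qquad \delta y'=P_1\eta,\qquad \delta z^{(k-1)}=P_2\eta.
\end{equation}
The submodule $M_0=F[\delta]\eta$ is free of rank one and has finite codimension in $M$.

\medskip
\noindent{\bf Claim.} $M$ is free of rank one.

\noindent By Fact \ref{pid} it is enough to show that $M$ has no nonzero submodule $N$ of finite dimension over $F$. Suppose it has one. Let $b_1,\dots,b_{k+3}$ be the symbols in \eqref{basis} other than the $\eta^{(j)}$, in the order listed, and put $M_i=M_{i-1}+Fb_i$. Then $\delta b_i\in M_{i-1}$, so each $M_i$ is a submodule. Since $N\cap M_0=0$, there is a least $i\geq 1$ with $N\cap M_i\neq 0$. Choose $a\in N\cap(b_i+M_{i-1})$. Then $a\neq 0$, and $\delta a\in N\cap M_{i-1}=0$. Write
\begin{displaymath}
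a=B\eta+\lambda_0x+\lambda_1y'+\mu y+\lambda_2z^{(k-1)}+\sum_{j<k-1}\nu_jz^{(j)},
\end{displaymath}
with $B\in F[\delta]$ and the other coefficients in $F$. The vanishing of the coefficients of $b_1,\dots,b_{k+3}$ in $\delta a$ says that
\begin{displaymath}
\lambda_0'=\lambda_1''=\lambda_2^{(k)}=0,\qquad \mu=-\lambda_1',\qquad \nu_j=(-\delta)^{k-1-j}\lambda_2.
\end{displaymath}
No element of $F\setminus\QQ$ is killed by a power of $\delta$, because differentiation raises its order in $\xi$. So the $\lambda_i$ lie in $\QQ$. The component of $\delta a$ in $M_0$ gives the equality of operators
\begin{equation}\label{ops}
\delta B+\lambda_0P_0+\lambda_1P_1+\lambda_2P_2=0.
\end{equation}
The $\QQ$-linear map $F[\delta]\to F$ sending $\sum c_j\delta^j$ to $\sum(-1)^jc_j^{(j)}$ vanishes on $\delta F[\delta]$, and it sends $P_i$ to $2(-1)^{i+1}\xi^{(2i+1)}$. Applied to \eqref{ops} it gives
\begin{displaymath}
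-\lambda_0\xi'+\lambda_1\xi'''-\lambda_2\xi^{(5)}=0.
\end{displaymath}
Hence all the $\lambda_i$ vanish, and so do $\mu$ and the $\nu_j$. Then $\delta B=0$ in the domain $F[\delta]$, so $B=0$. Thus $a=0$, a contradiction, and the claim follows.
\medskip

Let $u$ be a free generator of $M$, and let $E$ be the fraction field of the symmetric algebra of $M$ over $F$. The action of $\delta$ on $F$ and $M$ extends to a derivation of $E$. Every $F$-basis of $M$ is algebraically independent over $F$ and generates $E$ over $F$. Taking the basis $u,u',u'',\dots$ we see that $E=\QQ\gen{\xi,u}$, with $\xi,u$ differentially independent.

(1) Put $[ij]=\xi^{(i)}\eta^{(j)}-\xi^{(j)}\eta^{(i)}$. By \eqref{wron},
\begin{gather*}
x'=[01],\qquad x''=[02],\qquad x'''=[03]+[12],\\
y''=[12],\qquad y'''=[13],\qquad z^{(k)}=[23].
\end{gather*}
The Pl\"ucker relation $[01][23]-[02][13]+[03][12]=0$ is therefore \eqref{E}. The left side of \eqref{lin} is the Wronskian of $\xi,\eta,f$, so it vanishes for $f=\xi$ and for $f=\eta$.

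(2) Since $x'\neq 0$, equation \eqref{E} shows that $z^{(k)}\in\QQ\gen{x,y}$. We have $\eta'=(x'+\xi'\eta)/\xi$, and \eqref{lin} expresses the higher derivatives of $\xi$ and $\eta$. So the listed elements generate $E$. In particular $E$ is differentially algebraic over $\QQ\gen{x,y}$. As $E$ has differential transcendence degree two, $x$ and $y$ are differentially independent. Taking the basis \eqref{basis}, we see that $z,\dots,z^{(k-1)}$ are algebraically independent over $F\gen{\eta}(x,y,y')$, and this field contains $\QQ\gen{x,y}$.

It remains to show that $\xi,\xi',\eta$ are algebraically independent over $L_0=\QQ\gen{x,y,z}$. The $\xi^{(j)}$ together with \eqref{basis} are algebraically independent generators of $E$ over $\QQ$. So $SL_2(\QQ)$ acts on $E$ by multiplying each row $(\xi^{(j)},\eta^{(j)})$ on the right and fixing $b_1,\dots,b_{k+3}$. The $[ij]$ are invariant, so this action commutes with $\delta$ and fixes $L_0$ pointwise. Hence a polynomial over $L_0$ that vanishes at
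\begin{displaymath}
\Xi=\begin{pmatrix}\xi&\eta\\ \xi'&\eta'\end{pmatrix}
\end{displaymath}
vanishes on $\Xi\cdot SL_2(\QQ)$. By Zariski density it vanishes on all matrices over $E$ of determinant $x'$. If it does not involve the lower right entry, it must then be zero.
\end{proof}

For the rest of this section $K$ is any $\Delta$-field, $\Delta=\{\delta_1,\dots,\delta_m\}$, and the prime denotes $\delta=\delta_1$. Angle brackets denote generation as a $\Delta$-field, unless they carry the subscript $\delta$. Let $\Theta$ be the set of monomials in $\delta_2,\dots,\delta_m$, so that $\Theta=\{1\}$ if $m=1$. Let $\xi,u$ be $\Delta$-indeterminates over $K$, take $x,y,z\in\QQ\gen{\xi,u}_\delta$ as in Proposition \ref{param}, and put
\begin{displaymath}
L=K\gen{x,y,z}\subseteq K\gen{\xi,u}.
\end{displaymath}
Since $\xi$ and $u$ are $\Delta$-algebraic over $K\gen{x,y}$, the pair $x,y$ is a $\Delta$-transcendence basis of $K\gen{\xi,u}$, and hence of $L$, over $K$. Let $\bar w$ be a finite, possibly empty, tuple of $\Delta$-indeterminates over $L$.

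\begin{lemma}\label{noalg}
Equation \eqref{R} has no solution in $L\gen{\bar w}^{\alg}$.
\end{lemma}

\begin{proof}
We first recall a classical reduction going back to Liouville. Let $F$ be an algebraically closed $\delta$-field containing $x$ and $y$, and let $\tau$ be transcendental over $F$ with $\tau'\in F$. We show that if \eqref{R} has a solution $\rho$ in $F(\tau)^{\alg}$, then it has one in $F$. Embed $F(\tau)^{\alg}$ over $F(\tau)$ in the field of Puiseux series in $1/\tau$ over $F$, with the derivation given termwise by $(c\tau^q)'=c'\tau^q+qc\tau'\tau^{q-1}$. The embedding respects $\delta$, by uniqueness of the extension of a derivation. This derivation does not raise the degree in $\tau$. If $\rho$ had positive degree, the term $x'\rho^2$ of \eqref{R} would have larger degree than all the others. So $\rho$ has degree at most zero, and its constant term is a solution of \eqref{R} in $F$.

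Now let $F_0=K\gen{x,y,\bar w}$. We have $z^{(k)}\in F_0$, so $L\gen{\bar w}$ is generated as a field over $F_0$ by the $(\theta z)^{(j)}$ with $\theta\in\Theta$ and $j<k$. Any finite set of these lies in a field obtained from $F_0$ by finitely many adjunctions of an element whose $\delta$-derivative is already present. By the first paragraph, it suffices to show that \eqref{R} has no solution in $F_0^{\alg}$.

Let $F_1$ be the $\delta$-field generated over $K\gen{x,\bar w}$ by the $\theta y$ with $1\neq\theta\in\Theta$. Then $y$ is a $\delta$-indeterminate over $F_1$ and $F_0=F_1\gen{y}_\delta$. So $F_0^{\alg}$ is a jet field with $D=\delta$ and $\dd_j=\dd/\dd y^{(j)}$. Suppose $\rho\in F_0^{\alg}$ solves \eqref{R}. If $r=\ord\rho\geq 2$, applying $\dd_{r+1}$ to \eqref{R} gives $x'\dd_r\rho=0$, which is absurd. So $\ord\rho\leq 1$, and applying $\dd_2$ gives $\dd_1\rho=-1/x'$. In particular $\dd_1^2\rho=\dd_0\dd_1\rho=0$, and therefore
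\begin{displaymath}
\dd_1^2(\rho')=(\dd_1^2\rho)'+2\dd_0\dd_1\rho=0.
\end{displaymath}
Applying $\dd_1^2$ to \eqref{R} now gives $2x'(\dd_1\rho)^2=0$, a contradiction.
\end{proof}

We can now prove the algebraic form of our result.

\begin{theorem}\label{main}
Let $K$ be any field of characteristic zero with $m\geq 1$ commuting derivations. The $\Delta$-subfield $L$ of $K\gen{\xi,u}$ is not flat over $K$. More generally, $L\gen{\bar w}$ is not flat over $K$ for any finite tuple $\bar w$ of $\Delta$-indeterminates.
\end{theorem}

\begin{proof}
Suppose $A=L\gen{\bar w}^{\alg}$ equals $K\gen{v_1,\dots,v_d}^{\alg}$, with $v_1,\dots,v_d$ $\Delta$-algebraically independent over $K$. The elements $(\theta v_i)^{(j)}$, for $\theta\in\Theta$, $i\leq d$ and $j\geq 0$, form a transcendence basis of $A$ over $K$. As $x$ is transcendental over $K$, its partial derivative with respect to one of them is nonzero. Say this element is $v^{(j)}$, where $v=\theta v_i$. Let $F$ be the $\delta$-field generated over $K$ by all the other elements of $\Theta v_1\cup\dots\cup\Theta v_d$. Then $A=F\gen{v}_\delta^{\alg}$ is a jet field in which $\ord x\geq 0$. Proposition \ref{key}, applied to $x,y,z^{(k-3)}$ with $J=1$, gives a solution of \eqref{R} in $A$. This contradicts Lemma \ref{noalg}.
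\end{proof}

In a model of $DCF_{0,m}$, the model-theoretic algebraic closure of a set is the algebraic closure of the $\Delta$-field it generates \cite{Mc}. So the theorem has the following restatement.

\begin{corollary}
Let $\UU$ be a sufficiently saturated model of $DCF_{0,m}$, $m\geq 1$. There is a $\emptyset$-definable function $\phi:\UU^2\to\UU^3$ such that, for every small set $B$ and every $\bar a\in\UU^2$ generic over $B$, the tuple $\phi(\bar a)$ is not interalgebraic over $B$ with a point of any $\UU^d$ that is generic over $B$.
\end{corollary}

\begin{remark} \
\begin{enumerate}
\item Varying $\bar w$, we get unirational extensions that are not flat in every $\Delta$-transcendence degree $d\geq 2$. For $m=1$, Ritt's theorem shows that the number of parameters $\xi,u$ cannot be lowered.
\item The proof of Proposition \ref{param} shows that $\QQ\gen{\xi,u}_\delta$ is the function field, over $\QQ\gen{x,y,z}_\delta$, of the variety of matrices of determinant $x'$. So our example is the field of invariants of an action of $SL_2(\QQ)$ on $\QQ\gen{\xi,u}_\delta$ by differential automorphisms.
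\end{enumerate}
\end{remark}

\section{Smooth formulas and changes of the independent variable}

In control theory the functions $v_i$ are only required to be smooth and locally defined, so Theorem \ref{main} does not by itself settle the question asked there. We recall the definitions, following \cite{FLMR2}.

To a control system $\bar p'=f(t,\bar p,\bar q)$, with state $\bar p$ and input $\bar q$, one attaches the space with real coordinates $t,\bar p,\bar q,\bar q',\bar q'',\dots$ and the product topology. A function on an open subset is \emph{smooth} if locally it is a $C^\infty$ function of finitely many coordinates. A map between such spaces is smooth if its components are. The total derivative
\begin{displaymath}
\delta=\frac{\dd}{\dd t}+f\cdot\frac{\dd}{\dd\bar p}+\sum_{j\geq 0}\bar q^{(j+1)}\cdot\frac{\dd}{\dd\bar q^{(j)}}
\end{displaymath}
acts on smooth functions. The trivial system $\TT_d$ has $d$ inputs and no state. We write $s$ and $v_i^{(j)}$ for its coordinates, and $D$ for its total derivative.

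\begin{definition}
A control system is \emph{orbitally flat} on a nonempty open set $U$ if there is a smooth bijection, with smooth inverse, from an open subset of some $\TT_d$ onto $U$ that carries $D$ to $J\delta$ for a nowhere vanishing smooth function $J$. It is \emph{flat} on $U$ if moreover $s$ corresponds to $t$, in which case $J=1$.
\end{definition}

Note that the $v_i$ are allowed to depend explicitly on $t$. Flat systems are linearizable by dynamic feedback \cite{FLMR2}. Adding state variables driven by the given system is itself a dynamic feedback, so a system that becomes flat after such an addition is also linearizable by dynamic feedback.

On the region $x'\neq 0$, equation \eqref{E} is a control system with inputs $x''',y'''$ and state
\begin{displaymath}
(x,x',x'',\ y,y',y'',\ z,z',\dots,z^{(k-1)}).
\end{displaymath}
Let $\XX$ be this system with a finite, possibly empty, tuple $\bar w$ of further inputs that do not occur in the equations.

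\begin{lemma}\label{nosmooth}
No germ of a smooth function on $\XX$ satisfies \eqref{R}.
\end{lemma}

\begin{proof}
Put $\zeta=z^{(k-1)}$. The coefficient of $\dd/\dd\zeta$ in $\delta$ is
\begin{displaymath}
\frac{x''y'''-x'''y''+(y'')^2}{x'},
\end{displaymath}
and every other coefficient is $1$ or a coordinate. Suppose the germ $\rho$ satisfies
\begin{equation}\label{R2}
\delta\rho=-\rho^2+\frac{x''\rho-y''}{x'}.
\end{equation}
If $\rho$ depends on some $x^{(j)}$ with $j\geq 3$, take the largest such $j$. Differentiating \eqref{R2} with respect to $x^{(j+1)}$ gives $\dd\rho/\dd x^{(j)}=0$, a contradiction. In the same way, $\rho$ does not depend on any $y^{(j)}$ with $j\geq 3$, or on any $w_i^{(j)}$ with $j\geq 0$.

Differentiating \eqref{R2} with respect to $x'''$ and $y'''$ now shows that $\rho$ is killed by
\begin{displaymath}
\frac{\dd}{\dd x''}-\frac{y''}{x'}\frac{\dd}{\dd\zeta}\qquad\text{and}\qquad\frac{\dd}{\dd y''}+\frac{x''}{x'}\frac{\dd}{\dd\zeta}.
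\end{displaymath}
The bracket of these vector fields is $(2/x')\,\dd/\dd\zeta$. So $\rho$ is independent of $\zeta$, $x''$ and $y''$. Differentiating \eqref{R2} with respect to $x''$ and $y''$ then gives
\begin{displaymath}
\frac{\dd\rho}{\dd x'}=\frac{\rho}{x'},\qquad\frac{\dd\rho}{\dd y'}=-\frac{1}{x'}.
\end{displaymath}
The mixed derivative $\dd^2\rho/\dd x'\dd y'$ is $-1/(x')^2$ when computed from the first equation, and $1/(x')^2$ when computed from the second. This is a contradiction.
\end{proof}

\begin{theorem}\label{smooth}
Let $k\geq 3$.
\begin{enumerate}
\item If the three state variables $\xi,\xi_1,\eta$, subject to
\begin{displaymath}
\xi'=\xi_1,\qquad \xi_1'=\frac{x''\xi_1-y''\xi}{x'},\qquad \eta'=\frac{x'+\xi_1\eta}{\xi},
\end{displaymath}
are added to the system \eqref{E}, the resulting system is flat on the complement of an algebraic hypersurface. In particular, \eqref{E} is linearizable by dynamic feedback on a dense open set.
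\item The system $\XX$ is not flat on any nonempty open set.
\item If $k\geq 5$, the system $\XX$ is not orbitally flat on any nonempty open set.
\end{enumerate}
\end{theorem}

\begin{proof}
(1) By Proposition \ref{param}, the differential field generated over $\QQ$ by the coordinates of the extended system, other than $t$, is $\QQ\gen{\xi,u}$. So these coordinates and the coordinates $\xi^{(j)},u^{(j)}$ of $\TT_2$ are rational functions of each other, compatibly with the total derivatives. On each side all these coordinates are derivatives of finitely many of them, so all the denominators divide powers of a single polynomial. After removing a hypersurface on each side, and setting $s=t$, we obtain mutually inverse smooth maps.

(2) and (3). Suppose that $\XX$ is flat on $U$, or that $k\geq 5$ and $\XX$ is orbitally flat on $U$. Identify $U$ with an open subset of $\TT_d$. Then $D=J\delta$, and $J=Dt$.

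We first pass to a field of germs. Let $A_0$ be the smallest $\QQ$-algebra of smooth functions on $U$ that contains the coordinates of $\XX$ and is stable under $D$ and all the $\dd/\dd v_i^{(j)}$. It is countable. The boundary of the zero set of a member of $A_0$ is closed and nowhere dense, and $U$ is a Baire space, being open in a countable power of $\RR$. So some point $a\in U$ lies on none of these boundaries. Each member of $A_0$ then either vanishes near $a$ or is nonzero at $a$. Hence the germs at $a$ of members of $A_0$ form a domain, whose fraction field $A$ consists of smooth germs. For each $i\leq d$, the derivations $D$ and $\dd_j=\dd/\dd v_i^{(j)}$ make $A$ a jet field. In it we have $f'=Df/J$, equation \eqref{E} holds, and $x'\neq 0$.

Let $f=x$ in the flat case, and $f=z^{(k-5)}$ in the orbitally flat case. The form $df-f'\,dt$ is nonzero at $a$, because $f$ and $t$ are distinct coordinates of $\XX$. Near $a$ it is a finite combination of $ds$ and the $dv_i^{(j)}$, and it vanishes on $D$. Since $Ds=1$, it cannot also vanish on all the $\dd/\dd v_i^{(j)}$. So we can choose $i$ such that $\dd_jf-f'\dd_jt\neq 0$ for some $j$. We use the jet field structure given by this $i$.

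In the flat case $J=1$ and $\dd_jt=0$, so $\ord x\geq 0$. In the orbitally flat case, Lemma \ref{time} shows that $z^{(k-3)}=f''$ has order at least $0$ and at least $\ord J$. In both cases Proposition \ref{key} applies to $x,y,z^{(k-3)}$, and gives a solution of \eqref{R} in $A$. This contradicts Lemma \ref{nosmooth}.
\end{proof}

\begin{remark} \
\begin{enumerate}
\item The same proof works with holomorphic functions of complex coordinates in place of smooth functions.
\item The argument does not decide whether \eqref{E} is orbitally flat for $k=3$ or $k=4$. Also, since our examples remain non-flat when free inputs are added, they leave open whether a system that becomes flat after adding free inputs must be flat.
\end{enumerate}
\end{remark}

\begin{thebibliography}{99}

\bibitem{AP}
D. Avanessoff and J.-B. Pomet.
\newblock Flatness and Monge Parameterization of Two-Input Systems, Control-Affine with 4 States or General with 3 States.
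\newblock ESAIM: Control, Optimisation and Calculus of Variations 13, pp. 237--264 (2007).

\bibitem{Ca}
\'E. Cartan.
\newblock Sur l'\'equivalence absolue de certains syst\`emes d'\'equations diff\'erentielles et sur certaines familles de courbes.
\newblock Bulletin de la Soci\'et\'e Math\'ematique de France 42, pp. 12--48 (1914).

\bibitem{CLM}
B. Charlet, J. L\'evine and R. Marino.
\newblock On Dynamic Feedback Linearization.
\newblock Systems \& Control Letters 13, pp. 143--151 (1989).

\bibitem{Ch}
V. N. Chetverikov.
\newblock Flatness of Dynamically Linearizable Systems.
\newblock Differential Equations 40 (2004).

\bibitem{Fl}
M. Fliess.
\newblock Some Basic Structural Properties of Generalized Linear Systems.
\newblock Systems \& Control Letters 15, pp. 391--396 (1990).

\bibitem{FLMR1}
M. Fliess, J. L\'evine, P. Martin and P. Rouchon.
\newblock Flatness and Defect of Non-Linear Systems: Introductory Theory and Examples.
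\newblock International Journal of Control 61, pp. 1327--1361 (1995).

\bibitem{FLMR2}
M. Fliess, J. L\'evine, P. Martin and P. Rouchon.
\newblock A Lie--B\"acklund Approach to Equivalence and Flatness of Nonlinear Systems.
\newblock IEEE Transactions on Automatic Control 44, pp. 922--937 (1999).

\bibitem{FLMR3}
M. Fliess, J. L\'evine, P. Martin and P. Rouchon.
\newblock Some Open Questions Related to Flat Nonlinear Systems.
\newblock Open Problems in Mathematical Systems and Control Theory, Springer, pp. 99--103 (1999).

\bibitem{Hi}
D. Hilbert.
\newblock \"Uber den Begriff der Klasse von Differentialgleichungen.
\newblock Mathematische Annalen 73, pp. 95--108 (1912).

\bibitem{Ja}
N. Jacobson.
\newblock The Theory of Rings.
\newblock American Mathematical Society (1943).

\bibitem{LS}
O. Le\'on S\'anchez.
\newblock Geometric Axioms for Differentially Closed Fields with Several Commuting Derivations.
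\newblock Journal of Algebra 362, pp. 107--116 (2012).

\bibitem{Le}
J. L\'evine.
\newblock On the Equivalence between Differential Flatness and Dynamic Feedback Linearizability.
\newblock IFAC Proceedings Volumes 40 (2007).

\bibitem{MR}
P. Martin and P. Rouchon.
\newblock Feedback Linearization and Driftless Systems.
\newblock Mathematics of Control, Signals, and Systems 7, pp. 235--254 (1994).

\bibitem{Mc}
T. McGrail.
\newblock The Model Theory of Differential Fields with Finitely Many Commuting Derivations.
\newblock The Journal of Symbolic Logic 65, pp. 885--913 (2000).

\bibitem{Ol}
F. Ollivier.
\newblock Une r\'eponse n\'egative au probl\`eme de L\"uroth diff\'erentiel en dimension 2.
\newblock Comptes Rendus de l'Acad\'emie des Sciences, S\'erie I, 327, pp. 881--886 (1998).

\bibitem{PiPi}
D. Pierce and A. Pillay.
\newblock A Note on the Axioms for Differentially Closed Fields of Characteristic Zero.
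\newblock Journal of Algebra 204, pp. 108--115 (1998).

\bibitem{Ri}
J. F. Ritt.
\newblock Differential Algebra.
\newblock American Mathematical Society Colloquium Publications 33 (1950).

\bibitem{Ro}
P. Rouchon.
\newblock Necessary Condition and Genericity of Dynamic Feedback Linearization.
\newblock Journal of Mathematical Systems, Estimation, and Control 5 (1995).

\bibitem{Sl}
W. M. Sluis.
\newblock A Necessary Condition for Dynamic Feedback Linearization.
\newblock Systems \& Control Letters 21, pp. 277--283 (1993).

\end{thebibliography}

\end{document}
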